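\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{mathrsfs}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{mthm}{Theorem}
\renewcommand{\themthm}{\Alph{mthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rems}[thm]{Remarks}

\def\RR{\mathbf{R}}
\def\ZZ{\mathbf{Z}}
\def\TT{\mathbf{T}}
\def\GL{\mathrm{GL}}
\def\SL{\mathrm{SL}}
\def\Hom{\mathrm{Hom}}
\def\Aut{\mathrm{Aut}}
\def\hh{\mathfrak{h}}
\def\pp{\mathfrak{p}}
\def\nn{\mathfrak{n}}
\def\ga{\mathfrak{a}}
\def\se{\subseteq}
\def\ro{\varrho}
\def\fhi{\varphi}
\def\eps{\varepsilon}
\def\wt{\widetilde}
\def\wh{\widehat}

\title{Global measurable rigidity for smooth actions of product groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
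We classify the weakly mixing, volume-preserving $C^\infty$ actions of a product of finitely generated groups on a closed manifold in which every factor has a spectral gap. Each such action is measurably isomorphic to an affine action on the quotient of a finite volume homogeneous space by a compact group. The model has the same dimension as the manifold, and the isomorphism is smooth outside sets of arbitrarily small measure.

No hyperbolicity, invariant geometric structure or dimension bound is assumed, and the factors may be free groups. For weakly mixing actions, this turns the theorem of Furman and Monod on the derivative cocycle into a theorem on the action itself.
\end{abstract}
\maketitle

\section{Introduction and Statement of the Main Results}

\subsection{Actions on Manifolds}
Suppose that two groups of volume-preserving diffeomorphisms of a closed manifold commute, and that each of them is ergodic in a robust way. Do they have to come from a homogeneous space?

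For lattices of higher rank, the corresponding question is the classification problem of Zimmer's programme~\cite{ZimmerICM}. For products of general groups, the subject was opened by Furman and Monod~\cite{FM}. They listed three kinds of examples (semi-simple, nilpotent and compact) and showed, for ergodic Kazhdan factors, that the derivative cocycle cannot distinguish an arbitrary action from these. More precisely, either the action is measurably a bilateral translation action on a compact group, or its derivative is virtually given by linear representations of the factors, modulo an amenable group. In the second case, their theorem leaves the action itself undetermined.

We determine it whenever it is weakly mixing. A transformation of a homogeneous space $H/\Delta$ is \emph{affine} if it is a translation composed with an automorphism of $H$ preserving $\Delta$. A measurable map is \emph{Lusin smooth} if it agrees with $C^\infty$ maps on compact sets whose complements have arbitrarily small measure.

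\begin{mthm}[Global Rigidity]\label{T:main}
Let $G=\Gamma_1\times\cdots\times\Gamma_n$ be a product of $n\ge2$ finitely generated groups, acting by volume-preserving $C^\infty$ diffeomorphisms on a closed manifold $M$ of positive dimension. Assume:
\begin{itemize}
\item[(SG)] Each $\Gamma_i$ acts with a spectral gap on $L^2_0(M)$;
\item[(WM)] The $G$-action is weakly mixing.
\end{itemize}
Then there exist:
\begin{itemize}
\item[$(\mathrm{Aff}_1)$] A connected Lie group $H$, a lattice $\Delta<H$ and a compact Lie group $K$ with $\dim H-\dim K=\dim M$;
\item[$(\mathrm{Aff}_2)$] An extension $1\to K\to\wt G\to G\to1$ and an action of $\wt G$ on $H/\Delta$ by affine transformations, in which $K$ acts essentially freely;
\item[$(\mathrm{Aff}_3)$] A Lusin smooth map $H/\Delta\to M$, with surjective derivative almost everywhere, which induces an isomorphism of probability $G$-spaces
\[
K\backslash(H/\Delta)\ \cong\ M.
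\]
\end{itemize}
\end{mthm}

Failure of weak mixing means exactly that the compact example of~\cite{FM} occurs as a factor. We therefore obtain the following alternative.

\begin{cor}\label{C:dich}
Keep the assumptions of Theorem~\ref{T:main} except \textup{(WM)}; for instance, let the $\Gamma_i$ be Kazhdan groups acting ergodically. Then either $(\mathrm{Aff}_{1,2,3})$ hold, or $M$ has as a measurable factor a non-trivial compact Lie group, on which $\Gamma_1$ acts by left translations and the other $\Gamma_i$ by right translations.

If $n\ge3$, this compact group is finite. In that case $(\mathrm{Aff}_{1,2,3})$ hold as soon as all finite index subgroups of $G$ are ergodic.
\end{cor}

\begin{rems}
(1) The factors need have no rigidity of their own. For any two non-amenable finitely generated subgroups of $\SL_2(\ZZ)$, the tensor product action on $\TT^4$ satisfies (SG) and (WM), because each factor acts on $\ZZ^4\setminus\{0\}$ with amenable stabilisers.

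(2) One cannot expect the isomorphism to be a homeomorphism. The blow-up construction of Katok and Lewis~\cite{KL} transplants the preceding example, without changing it measurably, to a manifold that is not a torus.
\end{rems}

\subsection{Cocycle Superrigidity and Regularity}
Two of the ingredients can be stated independently. The first replaces the amenable error term of~\cite{FM} by a compact one.

Let $J$ be a real linear algebraic group. We view a cocycle $G\times X\to J$ as a $G$-action on a measurable principal $J$-bundle $P\to X$. A measurable principal subbundle $Q\se P$ with compact structure group $K<J$ will be called a \emph{linearising reduction} if for every $g\in G$ there is $l\in J$ with $gQ=Ql$. Such an $l$ normalises $K$. Thus $Q$ exists exactly when the cocycle is cohomologous to one that ranges in $N_J(K)$ and is a homomorphism modulo $K$.

\begin{mthm}[Cocycle Superrigidity]\label{T:cocycle}
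Let $G=\Gamma\times\Lambda$ be a finitely generated group with a weakly mixing action on a standard probability space $X$, such that both factors have a spectral gap. Then every cocycle $\alpha:G\times X\to J$ for which each $\alpha(g,-)$ is essentially bounded admits a linearising reduction.
\end{mthm}

The second ingredient concerns a single group.

\begin{mthm}[Regularity]\label{T:reg}
Let a finitely generated group $\Gamma$ act on a closed manifold $M$ by volume-preserving $C^\infty$ diffeomorphisms with a spectral gap. Let $E\to M$ be a smooth $\Gamma$-equivariant vector bundle. Suppose that the bundle of pairs of frames of $TM$ and $E$ admits a linearising reduction.

Then every measurable $\Gamma$-invariant section of $E$ is Lusin smooth.
\end{mthm}

These two theorems produce a finite-dimensional Lie algebra of vector fields, defined almost everywhere on a compact extension of $M$. It remains to integrate it, and this is not a formality. A Lusin smooth field need not have integral curves. Even when it does, bracket relations need not pass to the flows, as the horizontal and vertical flows of a translation surface with cone points show. We carry out the integration in Section~\ref{S:int} by means of two commuting random walks.

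\subsection{Further comments}
The closest classification result that we know is the recent theorem of Rodriguez Hertz and Wang~\cite{RW}. It treats \emph{real-analytic} actions, preserving an ergodic volume, of lattices in semi-simple groups whose non-compact factors all have rank at least two. Their conclusion is stronger than ours, since the conjugacy holds on an open set of full measure. Their argument and ours share the passage from a compact frame extension to a parallelism with constant brackets, and then to a homogeneous space. Their main tools are convergent coordinate germs and the Cartan action on the suspension, neither of which is available here.

Smooth classifications under hyperbolicity assumptions have been obtained for semi-simple groups and their lattices in~\cite{DSVX,LeeMal}. Measurable toral models appear in~\cite{KRH,BL}, for abelian actions of maximal rank and for lattice actions in the critical dimension. For the low-dimensional and isometric side of Zimmer's programme, see~\cite{BFH,LeeMil}. As for Theorem~\ref{T:cocycle}, a compact error term is due to Fisher and Margulis~\cite{FiM} in higher rank. Other superrigidity theorems for products, with simple targets or with an amenable error, can be found in~\cite{BF,Lee}.

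Several ideas below are borrowed. Playing the spectral gap of one factor against the other is Popa's device~\cite{Popa}. The use of directions on which a Lyapunov exponent vanishes goes back to Katok and Spatzier~\cite{KS}. Lemma~\ref{L:blocks} rests on the classical estimate for walks on expanders~\cite{AKS}, and the scales in Section~\ref{S:reg} are chosen by the method of P\'olya peaks.

\section{General Notations}
Putting $\Gamma=\Gamma_1$ and $\Lambda=\Gamma_2\times\cdots\times\Gamma_n$, we may always take $G=\Gamma\times\Lambda$. We write $\mu$ for the invariant probability measure on $M$ or $X$, and set $d=\dim M$, $V=\RR^d$. A spectral gap means that there are finitely supported probability measures on the group whose averaging operators on $L^2_0$ have arbitrarily small norm. A family of measurable functions is \emph{tight} if it is bounded in probability.

If both factors are ergodic and $G$ is weakly mixing, then each factor is weakly mixing. Indeed, a finite-dimensional representation of $\Gamma$ has finite multiplicity in $L^2_0$, and $\Lambda$ preserves its isotypic component.

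Given a linearising reduction $Q$, the group
\[
\wt G=\{(g,l)\in G\times J: gQ=Ql\}
\]
is an extension of $G$ by $K$. It acts on $P$ by $p\mapsto gpl^{-1}$. It preserves $Q$ and the probability measure $m$ on $Q$ built from $\mu$ and Haar measure. We denote the preimages of the factors by $\wt\Gamma,\wt\Lambda$. The length of an element of $\wt G$ is the word length of its image in $G$. Norms on $\wt G$-modules are always Euclidean and $K$-invariant.

For a finite-dimensional linear representation $W$ of a group, let $W^b$ be the subspace of vectors with bounded orbit.

\begin{lem}\label{L:bdd}
\textup{(i)} An invariant probability measure on $W$ is carried by $W^b$. A finite-dimensional affine action with an invariant probability measure has a fixed point. An equivariant map from a weakly mixing space to a finite-dimensional affine space is constant.

\textup{(ii)} A completely reducible linear group all of whose eigenvalues have modulus one is bounded.
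\end{lem}

\begin{proof}
If $g_n$ is unbounded on the span of the support, a limit of $g_n/\|g_n\|$ on that span is non-zero on a set of positive measure. That set escapes to infinity along a subsequence, contradicting invariance. The rest of~(i) follows by embedding the affine space in a linear one. In~(ii), the group has bounded traces, and the trace form is non-degenerate on the semi-simple algebra that it spans.
\end{proof}

Every probability measure $\nu$ on a Euclidean space has a \emph{centre}, equivariant under affine isometries. Take the unique minimiser of the proper, strictly convex function
\[
c\mapsto\int\Big(\sqrt{1+|w-c|^2}-\sqrt{1+|w|^2}\Big)\,d\nu(w).
\]

Two smooth maps that agree on a set have the same Taylor series at its density points. Hence Lusin smooth maps have derivatives almost everywhere. We shall use the following criterion.

\begin{lem}\label{L:lusin}
A measurable map having approximate Taylor expansions of all orders almost everywhere is Lusin smooth.
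\end{lem}

\begin{proof}
By~\cite{LT}, it agrees with a $C^k$ map on a compact set whose complement has measure less than $2^{-k}\epsilon$. On the closure of the set of density points of the intersection, the jets of these maps are compatible. Whitney's extension theorem concludes.
\end{proof}

\section{From Cocycle Superrigidity to Theorem~\ref{T:main}}\label{S:deduce}
We deduce here the main theorem from Theorems~\ref{T:cocycle} and~\ref{T:reg} and from Theorem~\ref{T:int} below. The remaining sections prove these three results.

\subsection{The Lie algebra}
By the descending chain condition for compact Lie groups, every linearising reduction contains a minimal one.

\begin{lem}[Constancy]\label{L:const}
Let $Q$ be a minimal linearising reduction over a weakly mixing space. Every $\wt G$-equivariant measurable map $f$ from $Q$ to a finite-dimensional affine $\wt G$-space, with $K$ acting continuously, is constant.
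\end{lem}

\begin{proof}
We may assume that the action is linear. The $K$-invariant polynomials of some bounded degree separate $K$-orbits and form a finite-dimensional $G$-module. By Lemma~\ref{L:bdd}(i), they are constant along $f$. Thus $f$ ranges in a single orbit $Kw$. Every $g\in G$ has a lift fixing $w$, so $f^{-1}(w)$ is a linearising reduction. By minimality, it is $Q$.
\end{proof}

Let $P_k\to M$ be the bundle of $k$-jets of charts, with structure group $J_k$. We regard the frame bundle $P_1$ as an open subset of the vector bundle $\Hom(V,TM)$, and measure distances there. By Theorem~\ref{T:cocycle}, there is a minimal linearising reduction $Q\se P_2$. Its group $K$ meets the unipotent kernel of $J_2\to J_1$ trivially, so we can also regard $Q$ as a subbundle of $P_1$.

\begin{lem}
The section of $P_2/K$ defined by $Q$ is Lusin smooth.
\end{lem}

\begin{proof}
As $K$ is compact, there is an algebraic $J_2$-module $W$ containing a vector with stabiliser $K$. Its orbit is an embedded copy of $J_2/K$. Let $E_W$ be the associated bundle. The group $G=\wt G/K$ acts on $W^K$, and hence on the smooth bundle $E=\Hom(W^K,E_W)$. A point $p\in Q$ over $x$ is an isomorphism $W\to(E_W)_x$. Its restriction to $W^K$ depends only on $x$, and defines an invariant section of $E$ that determines $Q$. Since $Q$ induces a linearising reduction for $TM$ and $E$, Theorem~\ref{T:reg} applies.
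\end{proof}

A $2$-jet identifies the tangent space of $P_1$ at the underlying frame with $V\oplus\mathfrak{gl}(V)$. Changing the $2$-jet changes this identification by a linear representation of $J_2$. Therefore, along $Q$, the derivative of $g\in\wt G$ on $P_1$ is a linear map $\ro(g)$ independent of the point.

The tangent space to $Q\se P_1$ is defined almost everywhere. It is a subspace of $V\oplus\mathfrak{gl}(V)$ projecting onto $V$ with kernel the Lie algebra $\mathfrak k$ of $K$. Such subspaces form an affine space, so by Lemma~\ref{L:const} the tangent space is a constant, $\ro$-invariant subspace $\hh$. We obtain Lusin smooth vector fields $X_v$ on $Q$, for $v\in\hh$, which trivialise its tangent bundle and satisfy
\[
g_*X_v=X_{\ro(g)v}\qquad(g\in\wt G).
\]
By Lemma~\ref{L:const} again, their brackets have constant coefficients and their divergences for $m$ are constant. Thus $[X_u,X_v]=-X_{[u,v]}$ makes $\hh$ a Lie algebra, on which $\ro$ acts by automorphisms. Let $H$ be the simply connected Lie group of $\hh$, and write $|h|=|\log h|$ near the identity. We keep the letter $\ro$ for the action on $H$. The divergence integrates to a $\ro$-invariant character $\varkappa:H\to\RR_{>0}$.

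\subsection{Approximate flows}\label{S:flows}
Choose a compact set $\Omega\se M$ of measure close to one, over which $Q$ coincides with a smooth $K$-subbundle $Q'\se P_2$ defined over a neighbourhood $U$ of $\Omega$. We may assume that the density points of $\Omega$ are dense in it. Let $\wh\Omega$ be the part of $Q$ over $\Omega$. We view $Q'$ in $P_1$ too, and endow it with the measure built from $\mu$ and Haar measure.

Shrinking $U$, extend the fields $X_v$ from $\wh\Omega$ to a smooth $K$-equivariant parallelism $X'_v$ of $Q'$. For $h=\exp v$ small, let $\fhi_h$ be the time one map of $X'_v$. The maps $h\mapsto\fhi_h(p)$, $p\in\wh\Omega$, form a compact family of charts of $Q'$. We write $O(s^\infty)$ for a quantity that is $O(s^k)$ for every $k$.

\begin{lem}\label{L:flows}
\textup{(i)} If $p\in Q'$ is within distance $s$ of $\wh\Omega$ and $|h|,|h'|\le s$, then
\[
\fhi_h\fhi_{h'}(p)=\fhi_{hh'}(p)+O(s^\infty),\qquad \mathrm{Jac}_p(\fhi_h)=\varkappa(h)+O(s^\infty).
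\]
\textup{(ii)} There is $L$ such that the following holds for all $p$ in an invariant conull set. If $g\in\wt G$ has length at most $\ell\ge1$, if $p,gp\in\wh\Omega$ and if $|h|\le e^{-L\ell}s$, then
\[
g\,\fhi_h(p)=\fhi_{\ro(g)h}(gp)+O(s^\infty),
\]
with constants independent of $g$, $\ell$ and $p$.
\end{lem}

\begin{proof}
The bracket and divergence identities for $X'$ hold to infinite order on $\wh\Omega$. Hence the formulas in~(i) hold as identities of Taylor series there.

Similarly, over a density point of $\Omega\cap g^{-1}\Omega$, the map $g$ carries $Q'$ and $X'_v$ to $Q'$ and $X'_{\ro(g)v}$ to infinite order. So the two sides of~(ii) have the same Taylor series in $h$. Now a word of length $\ell$ has $C^k$ norm at most $C_ke^{Lk\ell}$, with $L$ independent of $k$. To see this, rescale the successive charts along an orbit geometrically, so that each letter becomes a contraction with bounded higher derivatives; compositions of such maps are bounded in $C^k$. Taylor's formula gives~(ii) after enlarging $L$.
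\end{proof}

\begin{thm}[Integration]\label{T:int}
If $\mu(\Omega)$ is close enough to one, there is a continuous homomorphism $T:H\to\Aut(Q,m)$ such that $gT_hg^{-1}=T_{\ro(g)h}$ for all $g\in\wt G$, $h\in H$. Moreover, there is $c>0$ such that for every $k$
\begin{equation}\label{e:taylor}
\sup_{|h|\le r}\ m\big\{p\in\wh\Omega:\ \mathrm{dist}(T_hp,\fhi_h(p))>r^k\big\}=O(r^c).
\end{equation}
\end{thm}

\subsection{Proof of Theorem~\ref{T:main}}
Realise $T$ as a Borel action~\cite{Mackey}. Apply Fubini's theorem and the Borel--Cantelli lemma to~\eqref{e:taylor} along dyadic $r$. For almost every $p\in\wh\Omega$, the orbit map $h\mapsto T_hp$ then has at the identity the same approximate Taylor expansions as $h\mapsto\fhi_h(p)$.

The $\wt G$-translates of $\wh\Omega$ cover almost all of $Q$, and $T$ preserves $m$. It follows that almost every orbit map has approximate expansions of all orders at almost every $h\in H$, with derivative an isomorphism onto the tangent space of $Q$. By Lemma~\ref{L:lusin}, it is Lusin smooth. In particular, the stabiliser is discrete and, by the area formula, the orbit has positive measure.

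The group $\wt G$ is ergodic on $Q$ and permutes these orbits, so there are finitely many of them. Lemma~\ref{L:const}, applied to the permutation module, shows that there is only one. Thus $(Q,m)\cong H/\Delta$ for a lattice $\Delta$. The relation $gT_h=T_{\ro(g)h}\,g$ says that each $g\in\wt G$ agrees almost everywhere with an affine transformation. Finally, $K$ acts freely on $Q$ with quotient $M$, and $\dim\hh=d+\dim K$.\hfill\qedsymbol

\begin{proof}[Proof of Corollary~\ref{C:dich}]
If (WM) fails, then $M$ has a factor, not reduced to a point, on which $G$ acts through a transitive compact Lie group. The closures of $\Gamma$ and $\Lambda$ commute and are both transitive. Hence they are simply transitive, and are the left and right translations of one compact Lie group.

If $n\ge3$, the commuting groups $\Gamma_2$ and $\Gamma_3$ are both dense in it, so it is abelian. The spectral gap then forces it to be finite, and a finite index subgroup of $G$ fails to be ergodic.
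\end{proof}

\section{Preliminaries on Almost Invariant Sections}
Fix a non-principal ultrafilter on the positive integers; limits in $i$ are taken along it. The \emph{ultrapower} $X^*$ of a probability space $X$ is the probability space whose measurable functions are the sequences $(f_i)$ on $X$ that are tight along the ultrafilter, modulo those tending to zero in measure. Constant sequences make $X$ a factor of $X^*$. Sections of a vector bundle over $X^*$ are defined in the same way. A spectral gap passes from $X$ to $X^*$, which is then ergodic.

\begin{lem}\label{L:ultra}
Let $\Gamma$ have a spectral gap on $X$ and let $\Gamma'$ be a normal subgroup with amenable quotient. Let $\Gamma'$ act isometrically on a measurable Euclidean vector bundle over $X$. Then the $\Gamma'$-invariant sections over $X^*$ form a finite-dimensional space, and they all come from $X$.
\end{lem}

\begin{proof}
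The amenable group $\Gamma/\Gamma'$ has a spectral gap on the algebra of $\Gamma'$-invariant subsets of $X^*$. Amenable groups have no spectral gap on non-atomic spaces~\cite{Schmidt}. So this algebra has an atom, and is finite by ergodicity. The pointwise inner products of invariant sections are constant on its atoms. Hence invariant sections are bounded and form a finite-dimensional space.

Suppose that an invariant section $(f_i)$ does not come from $X$. We can take the $f_i$ uniformly bounded. After subtracting their weak limit, which is invariant, they tend to zero weakly but not in norm. For any $k$, we can then choose $k$ terms of the sequence that are as nearly orthogonal and as nearly invariant as we wish. This yields $k$ orthogonal non-zero invariant sections over $X^*$, which is impossible for $k$ large.
\end{proof}

\begin{lem}\label{L:tight}
Let a countable group $\Lambda$ act by affine isometries on a measurable Euclidean bundle over an ergodic probability space. If the orbit of the zero section is tight, then there is an invariant section.
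\end{lem}

\begin{proof}
This is well known. Let $\xi$ be the indicator function of a large ball bundle, viewed in $L^2$ of the total space. Then $\inf_\lambda\langle\lambda\xi,\xi\rangle>0$, so the closed convex hull of $\Lambda\xi$ contains a non-zero invariant vector. Its square gives an invariant family of finite measures on the fibres, non-zero by ergodicity. Take their centres.
\end{proof}

\section{The Cocycle Superrigidity Theorem}
We keep the assumptions of Theorem~\ref{T:cocycle}. Call a measurable Euclidean metric on a $G$-vector bundle \emph{finite} if its translates span a finite-dimensional space of fields of quadratic forms.

\begin{lem}\label{L:finite}
If $P$ has a linearising reduction, then every associated vector bundle has a finite metric. Conversely, if the bundle associated to a faithful algebraic $J$-module $Z$ has a finite metric, then $P$ has a linearising reduction.
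\end{lem}

\begin{proof}
For the first statement, use the $K$-invariant quadratic forms.

For the second, let $W$ be the span of the translates of the metric, and $A$ the Zariski closure of $G$ in $\GL(W)$. Evaluation is a $(J\times G)$-equivariant map $e:P\to\Hom(W,S^2Z^*)$. Orbits of real algebraic groups are locally closed, so by ergodicity $e$ ranges in one $(J\times A)$-orbit. The $J$-orbits within it form a space $A/A'$, where $A'$ has finite index in an algebraic subgroup $A''$. We thus have an equivariant map $X\to A/A'$.

A Zariski-dense subgroup preserving a probability measure on a real algebraic variety acts on its support through a compact group~\cite{Shalom}. By weak mixing, the map to $A/A''$ is therefore constant, and then so is the map to $A/A'$. Hence $e$ ranges in a single orbit $Je_0$. The stabiliser of $e_0$ is compact since the image of $e_0$ contains a definite form, and $e^{-1}(e_0)$ is a linearising reduction.
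\end{proof}

We need three results of Furman and Monod. Replace $J$ by the algebraic hull of $\alpha$.
\begin{itemize}
\item[(a)] The conjugation into the hull can be chosen with a small positive power of its norm integrable~\cite[\S4, Controlled Conjugation]{FM}. So we may assume that $\log\|\alpha(g,-)^{\pm1}\|\in L^2(X)$ for all $g$.
\item[(b)] The hulls $J_\Gamma,J_\Lambda$ of the restrictions to the factors are normal in $J$. Modulo either of them, $\alpha$ is cohomologous to a homomorphism~\cite[\S4, Cocycle Splitting]{FM}. This uses only the ergodicity of the factors.
\item[(c)] There are finite index subgroups $\Gamma^*,\Lambda^*$ and a $(\Gamma^*\times\Lambda^*)$-invariant subset $X_0$ of a finite extension of $X$, on which both have a spectral gap, with the following property. Over $X_0$, a finite-valued map conjugates $\alpha$ into the identity component $J^0$, and the projection to the quotient $S$ of $J^0$ by its amenable radical is cohomologous to a homomorphism~\cite[\S7.2]{FM}.
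\end{itemize}
Let $R_u$ be the unipotent radical of $J$.

\subsection{The Reductive Quotient}
The group $J^0/R_u$ maps onto some $S\times\RR^j$ with compact kernel. Over $X_0$, each coordinate of the $\RR^j$-component of $\alpha$ is a cocycle with values in $L^2(X_0)$. Its mean is a homomorphism, and the remainder defines an affine action on $L^2_0(X_0)$. By the spectral gap, an affine averaging operator of $\Gamma^*$ has a unique fixed point. This point is fixed by $\Lambda^*$, which commutes with the operator. It is the only $\Lambda^*$-fixed point, so $\Gamma^*$ fixes it too.

Thus, over $X_0$, the cocycle in $J^0/R_u$ is cohomologous to a homomorphism modulo a compact normal subgroup. The bundle associated to a faithful $J/R_u$-module therefore has a metric over $X_0$ that is finite for $\Gamma^*\times\Lambda^*$. The map $X_0\to X$ is onto by weak mixing. Summing over its fibres gives a metric over $X$ that is finite for a finite index subgroup, hence for $G$. By Lemma~\ref{L:finite}, the cocycle in $J/R_u$ has a linearising reduction.

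\subsection{The Unipotent Radical}
Choose a series of normal algebraic subgroups of $J$ inside $R_u$ whose successive quotients are irreducible vector groups. Properties (a) and (b) pass to quotients of $J$. By induction, Theorem~\ref{T:cocycle} follows from the next statement.

\begin{prop}
Let $Z$ be a normal unipotent vector subgroup of $J$, irreducible as a $J$-module. If the cocycle in $J/Z$ has a linearising reduction, then so does $\alpha$.
\end{prop}

\begin{proof}
If $Z\not\se J_\Lambda$, then $J$ embeds in $J/Z\times J/J_\Lambda$, and we conclude by~(b) and Lemma~\ref{L:finite}. By symmetry, we can assume $Z\se J_\Gamma\cap J_\Lambda$.

Take a minimal linearising reduction $\bar Q$ for $J/Z$, with groups $\bar K$ and $\wt G$. The image of $\wt G$ in $J/Z$ is Zariski-dense. Hence $\bar K$ is normal and $\wt G$ acts irreducibly on $Z$.

\smallskip
\emph{The group $\wt G$ is bounded on $Z$.}
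Fix $\gamma\in\Gamma$ and consider its Oseledets splitting in a faithful $J$-module. By~(a), this splitting is invariant under the commuting group $\Lambda$. It is therefore preserved by the hull $J_\Lambda$. So all exponents of $\gamma$ on the Lie algebra of $J_\Lambda$ vanish, in particular those on $Z$. Computed in the frames of $\bar Q$, the latter are the logarithms of the moduli of the eigenvalues of any lift of $\gamma$. The normal subgroup $\wt\Gamma$ is completely reducible on $Z$, so it is bounded by Lemma~\ref{L:bdd}(ii). The same holds for $\wt\Lambda$, hence for $\wt G=\wt\Gamma\wt\Lambda$.

\smallskip
Thus $G$ acts isometrically on the bundle $\mathscr Z$ associated to $Z$. The preimage of $\bar K$ in $J$ is $Z\rtimes K$, with $K$ compact and unique up to conjugacy. We can therefore conjugate $\alpha$ into the form
\[
\alpha(g,x)=z(g,x)\,k(g,x)\,l_g,\qquad z(g,x)\in Z,\quad k(g,x)\in K,\quad l_g\in N_J(K).
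\]
We have $l_gl_{g'}\in Z^KKl_{gg'}$. Hence $b(g)(gx)=z(g,x)$ defines a cocycle
\[
b:G\longrightarrow L^0(\mathscr Z)/Z^K,
\]
where $Z^K$ stands for the constant sections. It suffices to show that $b$ is a coboundary, for then a further conjugation makes each $z(g,-)$ a constant in $Z^K$.

By irreducibility, $Z^K$ is $0$ or $Z$. Note also that every $\Gamma$-invariant section of $\mathscr Z$ lies in $Z^K$. Indeed, these sections form a finite-dimensional $G$-module, and evaluation on it is constant on $\bar Q$ by Lemma~\ref{L:const}. The same holds for $\Lambda$.

\smallskip
\emph{The set $b(\Lambda)$ has tight representatives.}
For each $\lambda$, choose a representative $f_\lambda$ and a number $t_\lambda\ge1$ with $\mu(|f_\lambda|\le t_\lambda)\ge3/4$, such that $t_\lambda$ is within $1$ of the infimum over all such choices. Consider any sequence $(f_i,t_i)$ of these pairs. The identity $(\gamma-1)b(\lambda)=(\lambda-1)b(\gamma)$ shows that, for fixed $\gamma\in\Gamma$, the sequence $\gamma f_i-f_i$ is the sum of a tight sequence and of constants $c_i\in Z^K$. Both $|f_i|$ and $|\gamma f_i|$ are at most $t_i$ on a set of measure $1/2$, so $c_i=O(t_i)$. The subset of $X^*$ where $F=(f_i/t_i)$ is finite is thus $\Gamma$-invariant, and hence conull.

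It remains to see that $t_i$ is bounded along the ultrafilter. If not, then $\gamma F-F\in Z^K$ for all $\gamma$. When $Z^K=0$, this says that $F$ is invariant. When $Z^K=Z$, it says that $F$ is equivariant for an affine $\Gamma$-action on $Z$; by Lemma~\ref{L:bdd}(i), it becomes invariant after subtracting a constant. In both cases, Lemma~\ref{L:ultra} and the preceding paragraph give $F\in Z^K$. This contradicts the near minimality of $t_i$.

\smallskip
\emph{The cocycle $b$ is a coboundary.}
If $Z^K=0$, then $b|_\Lambda$ is a coboundary by Lemma~\ref{L:tight}. If $Z^K=Z$, apply that lemma over the ergodic space $X^2$ to obtain
\[
b(\lambda)(x)-b(\lambda)(x')=(\lambda u-u)(x,x').
\]
The function $u(x,x')+u(x',x'')-u(x,x'')$ is $\Lambda$-equivariant, hence a $\Lambda$-fixed constant. Subtracting this constant from $u$, we get $u(x,x')=f(x)-f(x')$. So $b|_\Lambda$ is again a coboundary, and we can assume $b|_\Lambda=0$.

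Now each $b(\gamma)$ is $\Lambda$-fixed in the quotient. If $Z^K=0$, it is an invariant section, hence zero. If $Z^K=Z$, a representative is equivariant for an affine $\Lambda$-action, hence constant by Lemma~\ref{L:bdd}(i). Thus $b=0$.
\end{proof}

\section{The Regularity Theorem}\label{S:reg}
Let $u$ be an invariant section as in Theorem~\ref{T:reg}, let $Z$ be the model fibre of $E$, and let $Q$ be the linearising reduction. We shall magnify $u$ at the scales where it is least regular, and show that the limit is trivial.

Cover $M$, up to a null set, by finitely many disjoint piecewise smooth domains, each relatively compact in a chart where $\mu$ is Lebesgue measure and $E$ is trivial. Cubes are dyadic cubes in these charts. Fix $N\ge1$. In this section, \emph{polynomial} means polynomial of degree less than $N$. We use the Remez inequality in the following form: a polynomial bounded by $1$ on a fixed proportion of a cube or ball is bounded by a constant on all of it.

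\subsection{Approximation numbers}
Let $\eps_N(r,\eta)$ be the infimum of all $\eps>0$ with the following property. There is a set $A$ with $\mu(A)\ge1-\eta$ such that, for every ball $B$ of radius $r$, some $C^N$ section $\psi$ of $E$ satisfies
\[
\|\psi\|_{C^N}\le\eps r^{-N},\qquad |u-\psi|\le\eps\ \text{ on }A\cap B.
\]
This number is finite and non-decreasing in $r$. Let $q$ be the dimension of the space of $Z$-valued polynomials. Put $\eta_0=1/(2q+4)$ and $\eps(r)=\eps_N(r,\eta_0)$.

\begin{lem}[Amplification]\label{L:amp}
There is $C$ such that $\eps_N(r,2^{-n})\le C^n\eps(C^nr)$ for all $n\ge1$ and all small $r$.
\end{lem}

\begin{proof}
Choose a finitely supported probability measure $\sigma$ on $\Gamma$ whose operator on $L^2_0$ has norm at most $\eta_0/2$. Let $C$ be large, and let $A$ witness a number $\eps>\eps(C^nr)$. Let $A'$ be the set of $x$ such that $wx\notin A$ with $\sigma^{*n}$-probability at most $2\eta_0$. By Chebyshev's inequality, $\mu(A')\ge1-2^{-n}$.

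Let $B$ have radius $r$. Any $q+1$ points of $A'\cap B$ are sent into $A$ by a common $w$, and $wB$ lies in a ball of radius $C^nr$. Pull back by $w$ the section given for that ball, and take its Taylor polynomial at the centre of $B$. Since $u$ is invariant, this polynomial is within $C_1^n\eps$ of $u$ at the $q+1$ points. Its coefficients are at most $C_1^n\eps r^{-N}$. Here $C_1$ does not depend on $C$, $n$ or $r$. By Helly's theorem, a single such polynomial works on all of $A'\cap B$.
\end{proof}

Set
\[
\alpha_N=\liminf_{r\to0}\frac{\log\eps(r)}{\log r}\ \in[0,\infty].
\]
By Lemma~\ref{L:amp}, decreasing $\eta_0$ does not change $\alpha_N$. Approximating by constants therefore shows that $\alpha_N\ge\alpha_1$.

\begin{prop}\label{P:alpha}
We have $\alpha_N\ge N$ for every $N$.
\end{prop}

\begin{proof}[Deduction of Theorem~\ref{T:reg}]
Apply Lemma~\ref{L:amp} with $n$ a small multiple of $\log(1/r)$. This gives $\eps_N(r,r^\delta)<r^{N-1/2}$ for some $\delta>0$ and all small $r$. Let $A_j$ be the corresponding set for $r=2^{-j}$. Almost every $x$ is a density point of some $A=\bigcap_{j\ge j_0}A_j$. On $A\cap B(x,2^{-j})$, the section $u$ is within $O(2^{-j(N-1/2)})$ of a polynomial. By the Remez inequality, these polynomials converge to an approximate Taylor expansion of order $N-1$ at $x$. Now apply Lemma~\ref{L:lusin}.
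\end{proof}

\subsection{Magnification}
Suppose for a contradiction that $\alpha=\alpha_N<N$. There are scales $r_i\to0$ such that, with $\eps_i=\eps(r_i)$,
\begin{equation}\label{e:peak}
\eps(tr_i)\le(t^\alpha+o(1))\,\eps_i\qquad\text{for every }t>0.
\end{equation}
Indeed, $f(s)=-\log\eps(e^{-s})-\alpha s$ satisfies $\liminf f(s)/s=0$. Given $\delta>0$, take $s_0$ large with $f(s_0)<\delta s_0/4$. A point $s_1\ge0$ that minimises $f(s)+\delta|s-s_0|$ up to $\delta$ is at least $s_0/2$, and $f(s)\ge f(s_1)-\delta|s-s_1|-\delta$ for all $s\ge0$. Letting $\delta\to0$ gives~\eqref{e:peak}.

Let $t$ range over the powers of $2$, and call \emph{$t$-cubes} the cubes of the dyadic grid rescaled to have side $tr_i$. On each of them choose a polynomial $p_{t,i}$ minimising, up to $t^\alpha\eps_i$, the larger of the two numbers $\mathrm{median}|u-p|$ and $(tr_i)^N\|p\|$. Here $\|p\|$ is the norm of the coefficients. By Lemma~\ref{L:amp} and~\eqref{e:peak}, for each $n$ and all large $i$, there is a set of measure $1-2^{-n}$ on which $u$ is approximated at this scale with tolerance $O_n(t^\alpha\eps_i)$. On the cubes where that set has density at least $3/4$, the Remez inequality compares the approximant with $p_{t,i}$. We deduce that
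\begin{equation}\label{e:tight}
t^{-\alpha}F_t\quad\text{and}\quad t^{N-\alpha}\,\frac{r_i^N\|p_{t,i}\|}{\eps_i}\quad\text{are tight on $M^*$, uniformly in $t$,}
\end{equation}
where $F_t=\big((u-p_{t,i})/\eps_i\big)_i$.

Let $\mathscr A_t$ be the $\sigma$-algebra on $M^*$ given by the sequences that are constant on $t$-cubes. Let $\mathscr A$ be generated by all $\mathscr A_t$, and put $\mathscr S=\bigcap_t\mathscr A_t$. Both are $\Gamma$-invariant, because diffeomorphisms are bi-Lipschitz and most small cubes avoid the boundaries of much larger ones. By Lusin's theorem, functions coming from $M$ are $\mathscr S$-measurable.

\begin{lem}
We have $\alpha_1>0$.
\end{lem}

\begin{proof}
Suppose that $N=1$ and $\alpha=0$. If $t_i\to\infty$ slowly enough, then~\eqref{e:tight} persists for $t=t_i$, and gives a section $F$ over $M^*$. For $\gamma\in\Gamma$, the section
\[
\gamma F-F=\big((p_{t_i,i}-\gamma p_{t_i,i})/\eps_i\big)_i
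\]
is $\mathscr S$-measurable. Indeed, by~\eqref{e:tight} it varies by $O(t/t_i)$ on most $t$-cubes.

View $F$ as a $Z$-valued function on the fibred product $M^*\times_MQ$, and condition on $\mathscr S$ and $Q$. The difference of two conditionally independent copies of $F$ is $\wt\Gamma$-equivariant, so it lies in $Z^b$ by Lemma~\ref{L:bdd}(i). The conditional law of $F$ is thus carried by a coset of $Z^b$. Let $c$ be its centre for a $\wt\Gamma$-invariant norm on $Z^b$. Then $F-c$ is an invariant section of a Euclidean bundle, and comes from $M$ by Lemma~\ref{L:ultra}. Hence $F$ is $\mathscr S$-measurable.

So for every fixed $t$, off a set of measure $o(1)$, the section $u$ is within $o(\eps_i)$ of a function that is constant on $t$-cubes and of size $o(\eps_i/r_i)$. Discard also the $2r_i$-neighbourhood of the boundaries of these cubes, which has measure $O(1/t)$. For $t$ large, we obtain $\eps(r_i)=o(\eps_i)$, which is absurd.
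\end{proof}

From now on, therefore, $0<\alpha<N$. For $s<t$, the difference $F_t-F_s$ is tight and is a polynomial on each $s$-cube, so it is $\mathscr A$-measurable by the Remez inequality. Since $F_s\to0$ as $s\to0$, each $F_t$ is $\mathscr A$-measurable.

The translations $x\mapsto x+r_ih$ in the charts define a measure-preserving action $\tau$ of $\RR^d$ on $(M^*,\mathscr A)$. It is continuous and fixes $\mathscr S$. Approximating by step functions, we can thus define $\tau_h$ when $h$ is a measurable function on $M$. Each $\gamma\in\Gamma$ is affine on $t$-cubes up to $o(r_i)$, and such an error is invisible on $\mathscr A$. So $\gamma$ conjugates $\tau_h$ to $\tau_{D\gamma\,h}$.

Let $Y=(M^*,\mathscr A)\times_MQ$, and let $v\in V$ act on $Y$ as $\tau_{p(v)}$, where $p\in Q$ is the frame. We obtain a probability-preserving action of $V\rtimes\wt\Gamma$ on $Y$, continuous on $V$. We regard the $F_t$ as elements of $L^0(Y,Z)$.

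In the group algebra $\RR[V]$, write $\partial_v=[v]-1$. For a subspace $W\se V$, let $I_W$ be the ideal generated by the $\partial_w$, $w\in W$. Then $I_{W+W'}=I_W+I_{W'}$. Put $I=I_V$. An element $a\in I^N$ kills polynomials. Hence $aF_t=aF_{t'}$ for all $t'>t$, except where the translations involved leave a $t$-cube. The limit
\[
R(a)=\lim_{t\to\infty}aF_t\ \in L^0(Y,Z)\qquad(a\in I^N)
\]
therefore exists, and it has the following properties.
\begin{itemize}
\item[(R1)] $R$ is $\RR[V]$-linear and $\wt\Gamma$-equivariant.
\item[(R2)] For $n\ge N$, the function $R(\partial_{v_1}\cdots\partial_{v_n})$ depends continuously on the $v_j$ in measure. After division by $s^\alpha$, it is tight uniformly over $s>0$ and $|v_j|\le s$.
\end{itemize}
For equivariance, note that $\gamma F_t-F_t$ is piecewise smooth, and its $N$-th derivatives at scale $r_i$ are $O(t^{\alpha-N})$ in probability by~\eqref{e:tight}. For (R2), apply~\eqref{e:tight} with $t$ a large multiple of $s$.

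\subsection{A Liouville Theorem}
\begin{prop}\label{P:liouville}
The map $R$ vanishes.
\end{prop}

\begin{proof}
Let $\ga\se I^N$ be the kernel of $R$; it is an ideal. Let $\wt\Gamma_0$ be the preimage of the Zariski identity component of the closure of $\wt\Gamma$ in $\GL(V\oplus Z)$, and put $\Theta=[\wt\Gamma_0,\wt\Gamma_0]$. The Zariski closure of $\Theta$ is connected and has no non-trivial characters. The image $\Gamma'$ of $\Theta$ in $\Gamma$ is normal, with virtually abelian quotient. We shall use:
\begin{equation}\label{e:ap}
\text{a function in $L^2(Y)$ with precompact $\Theta$-orbit is $V$-invariant.}
\end{equation}
Indeed, its $\Theta K$-orbit is precompact too, so it is a limit of functions lying in finite-dimensional $\Theta K$-modules. Each such module amounts to a $\Gamma'$-invariant section over $M^*$ of a Euclidean bundle associated to $Q$. By Lemma~\ref{L:ultra}, it consists of functions on $Q$.

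\smallskip
\emph{Contracted directions.}
Fix $g\in\Theta$, and let $V^s\se V$, $Z^s\se Z$ be its stable subspaces. Let $a$ be a product of $N$ operators $\partial_v$ with $v\in V^s$. By (R1),
\[
R(a)(y)=g^{-n}\,R(g^na)(g^ny).
\]
By (R2), $R(g^na)$ is exponentially small in probability, whereas $g^{-n}$ grows at most polynomially on $Z/Z^s$. Hence $R(I_{V^s}^N)$ consists of $Z^s$-valued functions. The same holds for each pair $hV^s,hZ^s$ with $h\in\Theta$.

Let $W=\sum_hhV^s$. The submodule $\bigcap_hhZ^s$ is zero, since $g$ contracts it and has determinant one on it. For $k$ large, there is an array $(h_{jl})_{1\le j,l\le k}$ in $\Theta$ such that
\[
\sum_lh_{jl}V^s=W\ \text{ for all }j,\qquad \bigcap_jh_{j,l(j)}Z^s=0\ \text{ for all maps }j\mapsto l(j).
\]
Indeed, these are finitely many non-empty Zariski-open conditions on an irreducible variety. The second condition gives $\prod_jI^N_{h_{j,l(j)}V^s}\se\ga$. The first gives $I_W^{kN}\se\sum_lI^N_{h_{jl}V^s}$ for each $j$. Therefore $I_W^{k^2N}\se\ga$.

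Let $V_1$ be the span of the stable subspaces of all elements of $\Theta$. It is a finite sum of such spaces $W$, so $\ga$ contains a power of $I_{V_1}$.

\smallskip
\emph{The remaining directions.}
All eigenvalues of $\Theta$ on $V/V_1$ have modulus one. By Lemma~\ref{L:bdd}(ii), $\Theta$ is bounded on each composition factor $W'/W$ of $V/V_1$. We claim that, for $j\ge0$ and $n\ge N$,
\begin{equation}\label{e:descent}
I_W^{j+1}I_{W'}^n\se\ga\quad\Longrightarrow\quad I_W^jI_{W'}^{n+2}\se\ga.
\end{equation}
Consider $R(\partial_{w_1}\cdots\partial_{w_j}\partial_{v_0}\cdots\partial_{v_n})$ for $w_l\in W$ and $v_l\in W'$. By the hypothesis in~\eqref{e:descent}, it is additive in each $w_l$, hence linear by continuity, and it depends only on the classes of the $v_l$ modulo $W$. It thus defines a $\Theta$-equivariant measurable map
\[
\Psi:Y\times(W'/W)^{n+1}\longrightarrow Z'=\Hom(W^{\otimes j},Z).
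\]
With a Gaussian measure on the second factor, the source has a $\Theta$-invariant probability measure. So $\Psi$ takes its values in the subspace of $Z'$ on which $\Theta$ is bounded; by continuity, this holds for every value $\bar v$ of the second variable. The translates $\Psi(g\,\cdot,\bar v)=g\Psi(\cdot,g^{-1}\bar v)$ then form a precompact family in measure. Applying~\eqref{e:ap} to bounded continuous functions of $\Psi(\cdot,\bar v)$, we see that $\Psi(\cdot,\bar v)$ is $V$-invariant. This proves~\eqref{e:descent}.

Iterating~\eqref{e:descent} along a composition series gives $I^{n+1}\se\ga$ for some $n$. If $n\ge N$, then $R(\partial_{v_1}\cdots\partial_{v_n})$ is multi-additive, so it grows like $s^n$ under dilation by integers $s$. By (R2) and $\alpha<N$, it vanishes. Descending on $n$, we reach $I^N\se\ga$.
\end{proof}

\begin{proof}[Completion of the proof of Proposition~\ref{P:alpha}]
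In the charts, Proposition~\ref{P:liouville} says that for fixed $h_1,\dots,h_N$, the $N$-th difference of $u$ with steps $r_ih_j$ is $o(\eps_i)$ in measure. (One passes from frames to coordinates by step functions and continuity.)

Take $t$ large and $s$ small. In each $t$-cube, choose a uniformly random translate of the lattice of mesh $sr_i$. On this finite set, all $N$-th differences of $F_t$ tend to zero in probability. So $F_t$ agrees there, up to $o(1)$, with a polynomial $p'$. A coarse sublattice determines $p'$, so its coefficients at the scale of the cube are tight uniformly in $s$. As $F_t$ is $\mathscr A$-measurable, for $s$ small it is within $1/4$ of $p'$ off a set of arbitrarily small measure. Off that set, $u$ is within $\eps_i/4$ of $p_{t,i}+\eps_ip'$.

In probability, the coefficients of this last polynomial are
\[
O(t^{\alpha-N})\,\eps_ir_i^{-N}+O_t(\eps_ir_i^{1-N}).
\]
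Discard the cubes where they are too large, and the $2r_i$-neighbourhood of all boundaries. For $t$ large, the total discarded measure is less than $\eta_0$, and we find $\eps(r_i)\le\eps_i/2$. This is the desired contradiction.
\end{proof}

\section{Random Walks and the Integration Theorem}\label{S:int}
We return to the setting of Section~\ref{S:flows} and prove Theorem~\ref{T:int}. The maps $\fhi_h$ are extremely accurate, but only on a set of fixed measure. To compose $1/r$ steps of size $r$ and fill in loops, we need the exceptional set to be much smaller than $r^2$. We achieve this by first moving the point into $\wh\Omega$ with a group element that does not expand $h$. Two commuting random walks provide a half-plane of such elements, which leaves room to go around the bad ones.

\subsection{A Random Plane}
Let $D=\dim\hh$ and $\theta=1/(4D+1)$. Choose $\eta>0$ with $4(2\eta)^\theta\le e^{-2}$, and assume $\mu(\Omega)\ge1-\eta$. Choose finitely supported probability measures on $\Gamma$ and $\Lambda$ whose operators on $L^2_0(M)$ have norm at most $\eta$. Let $(\gamma_i)_{i\in\ZZ}$ and $(\lambda_j)_{j\in\ZZ}$ be independent two-sided left random walks with these step distributions, with $\gamma_0=\lambda_0=1$. For each \emph{site} $z=(i,j)\in\ZZ^2$, let $g_z\in\wt G$ be a lift of $\gamma_i\lambda_j$, with $g_0=1$.

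The numbers $|\ro(g_z)v|$ do not depend on the lifts. Apply the Oseledets theorem for $\ZZ^2$-actions~\cite[Theorem~2.4]{BRW} to the two shifts, skewed with $M$, acting on the bundle $Q\times_K\hh$. For almost every pair of paths, we obtain a splitting $\hh=\bigoplus\hh_\chi$, indexed by linear forms $\chi$ on $\RR^2$, with
\[
\log|\ro(g_z)v|=\chi(z)+o(|z|)\qquad\text{uniformly for unit vectors }v\in\hh_\chi.
\]
For a unit vector $a\in\RR^2$, put
\[
\pp_a=\bigoplus_{\chi(a)\le0}\hh_\chi,\qquad \nn_a=\bigoplus_{\chi(a)>0}\hh_\chi\ \se\ \pp_{-a}.
\]
The first space consists of the vectors that grow subexponentially in the direction $a$. The second consists of those that decay exponentially in the direction $-a$. Both are therefore subalgebras. We write $H_a,N_a$ for the corresponding local subgroups.

Let $r=2^{-n}$ and $b=\lfloor\epsilon n\rfloor$. We fix $\epsilon>0$ so small that $e^{2b\|\chi\|}\le r^{-1/10}$ for all $\chi$, and that $e^{L\ell}\le r^{-1/4}$ whenever $\ell$ is the length of a product of at most $10b$ steps of the walks. Then fix an integer $B$ with $e^{-Bb}\le r^{10}$ for $n$ large, and put $R=100DB^2b$.

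A site $z$ is \emph{good} for $x\in M$ if $g_zx\in\Omega$, and bad otherwise. Tile the plane by square \emph{blocks} of side $b$, and keep those that meet the disc of radius $2R$. Their number is bounded independently of $n$. A block is \emph{bad} for $x$ if more than a proportion $\theta$ of its sites are bad. Call $x$ \emph{typical} if it has at most $B^2$ bad blocks and Lemma~\ref{L:flows}(ii) holds over it. We use the same words for points of $Q$ over $x$.

\begin{lem}\label{L:blocks}
For almost every pair of paths and all large $n$, the atypical points have measure at most $r^{10}$, and the points having some bad block have measure at most $e^{-b}$.
\end{lem}

\begin{proof}
Consider $k$ given sites with distinct first coordinates, and condition on the $\Lambda$-path. For $x$ random, $\gamma_ix$ is a stationary Markov chain. The sites are all bad when this chain visits $k$ given sets of measure at most $\eta$ at $k$ given times. The transition operator between two such sets has norm at most $2\eta$. So this event has probability at most $(2\eta)^k$. The same holds for second coordinates.

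A bad block has a row, and also a column, with more than $\theta b$ bad sites. Among more than $B^2$ blocks, there are $B$ with disjoint projections on one of the two axes. There are $O((b2^b)^B)$ ways to choose these blocks, a line in each and a subset of that line. So atypicality has probability $O((4(2\eta)^\theta)^{bB})=O(e^{-2Bb})$. Likewise, having a bad block has probability $O(e^{-2b})$. Conclude with Markov's inequality and the Borel--Cantelli lemma.
\end{proof}

Fix such a pair of paths from now on.

\subsection{Correcting the Flows}
Write $p\approx q$ if the distance from $p$ to $q$ is $O(r^\infty)$, with uniform constants. The elements $g_z$ that occur have length $O(n)$. So they, their inverses and their derivatives are bounded by a fixed power of $1/r$ at all the points that occur, and they preserve the relation $\approx$.

For $p$ typical, cover each bad block by a disc of radius $b$. Merge intersecting discs repeatedly. This covers the bad blocks by the interiors of disjoint closed discs of total radius at most $B^2b$. A site is \emph{clear} for $(p,\chi)$ if it is good for $p$ and lies within distance $2b$ of a point of the half-disc
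\[
\{z\in\RR^2:\ |z|\le R,\ \chi(z)\le0\}
\]
outside these discs. We record:
\begin{itemize}
\item[$(*)$] Given $a$ and at most $4D$ typical points, there is a site within $2b$ of the ray $\RR_+a$ that is clear for all these points and for all $\chi$ with $\chi(a)\le0$.
\end{itemize}
Indeed, some point of the segment $[0,R]a$ avoids all their discs. Its block is bad for none of them, so it contains a common good site.

If $z$ is good for $p$ and $\ro(g_z)h$ is small, set
\[
h\cdot_zp=g_z^{-1}\fhi_{\ro(g_z)h}(g_zp)\ \in P_1.
\]
Call $h$ \emph{tiny} if $|h|\le r^A$, where $A$ is a constant so large that Lemma~\ref{L:flows}(ii) applies, with $s=r$, to $\ro(g_z)h$ and $g_{z'}g_z^{-1}$ for all $|z|,|z'|\le3R$. For tiny $h$, the point $h\cdot_zp$ is independent of the good site $z$, up to $\approx$. Call $h$ \emph{$\chi$-small} if $h=\exp(v)h'$ with $v\in\hh_\chi$, $|v|\le r^{9/10}$ and $h'$ tiny. For such $h$ and $n$ large, $|\ro(g_z)h|\le r^{3/4}$ at all sites with $|z|\le3R$ that are within $2b$ of the half-plane $\{\chi\le0\}$.

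\begin{lem}\label{L:chart}
Let $p$ be typical and let $h$ be $\chi$-small.
\begin{itemize}
\item[(i)] Up to $\approx$, the point $h\cdot p:=h\cdot_zp$ is the same for all sites $z$ clear for $(p,\chi)$.
\item[(ii)] If $y\in M$ is typical and the base point of $h\cdot p$ is $\approx y$, then $h\cdot p\approx q$ for some $q\in Q$ over $y$.
\item[(iii)] Suppose that $q\in Q$ is typical, $q\approx h\cdot p$, and $h'$ is $\chi'$-small. If $z$ is clear for $(p,\chi)$ and for $(q,\chi')$, then $h'\cdot q\approx(h'h)\cdot_zp$.
\end{itemize}
\end{lem}

\begin{proof}
(i) Join two points of the half-disc outside the discs by a segment. Wherever it crosses a disc, replace the chord by an arc of the boundary circle lying in the half-plane $\{\chi\le0\}$; at least one of the two arcs does. The resulting path has length $O(b)$, stays in the disc of radius $2R$ and meets no bad block. Hence any two clear sites are joined by a bounded number of good sites, all within $2b$ of the half-plane, with consecutive ones at distance at most $5b$. Apply Lemma~\ref{L:flows}(ii), with $s=r^{1/2}$, to each consecutive pair.

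(ii) By $(*)$, there is a site $z$ clear for $(p,\chi)$ and good for $y$. The point $g_z(h\cdot_zp)$ lies on the smooth bundle $Q'$, which coincides with $Q$ over $g_zy$.

(iii) This is Lemma~\ref{L:flows}(i) at the point $g_zp$.
\end{proof}

Two typical points have a common good site. So if they are within a sufficiently high power of $r$ of each other, then $q\approx h\cdot p$ for a tiny $h$, which is unique up to $O(r^\infty)$. We then put $\delta(p,q)=|h|$. Note that $p\approx q$ if and only if $\delta(p,q)=O(r^\infty)$.

\begin{lem}\label{L:step}
For $v\in\hh_\chi$ with $|v|\le r^{9/10}$, there is a measurable map $S_v:Q\to Q$ with the following properties.
\begin{itemize}
\item[(i)] If $p$ and $S_vp$ are typical, then $S_vp\approx\exp(v)\cdot p$.
\item[(ii)] If $p\approx q$ and $p,q,S_vp,S_vq$ are typical, then
\[
\delta(S_vp,S_vq)\le(1+O(|v|))\,\delta(p,q)+O(r^\infty).
\]
\item[(iii)] The measure $(S_v)_*m$ is within $O(r^9)$ of $m$ in total variation.
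\end{itemize}
\end{lem}

\begin{proof}
Choose a measurable $K$-equivariant isomorphism $\iota:Q'\to Q|_U$ over $U$ which, in each fibre, moves points exactly by the distance between the two $K$-orbits. It preserves the measures.

Partition $M$ by a grid of mesh $r^{A'}$, with $A'$ a constant much larger than $A$. On a cell with no typical point, let $S_v$ be the identity. In any other cell, choose a typical point $x_0$ and a site $z$ clear for $(x_0,\chi)$. Over that cell, set
\[
S_v=g_z^{-1}\circ\iota\circ\fhi_{\ro(g_z)\exp v}\circ\iota^{-1}\circ g_z.
\]
Over the union of the cells using a given $z$, this map is injective, with Jacobian $\varkappa(\exp v)+O(r^\infty)$. There are $O(n^2)$ sites. So by Lemma~\ref{L:blocks}, both $p$ and $S_vp$ are typical off a set of measure $O(r^9)$.

Take such a point $p$. By the choice of $A'$, we have $p\approx h\cdot p_0$ for some tiny $h$ and some $p_0\in Q$ over $x_0$. Since $h$ is tiny, we may compute $h\cdot p_0$ at the site $z$. Thus $g_zp$ is within $O(r^\infty)$ of $Q'$, and $\iota^{-1}$ moves it by $O(r^\infty)$. By Lemma~\ref{L:flows}(i), the flow then takes it to within $O(r^\infty)$ of $g_z\big((\exp(v)h)\cdot p_0\big)$. By Lemma~\ref{L:chart}(ii), applied to the base point of $S_vp$, the map $\iota$ moves the result by $O(r^\infty)$ as well. Hence
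\[
S_vp\approx(\exp(v)h)\cdot p_0\approx\exp(v)\cdot p,
\]
using Lemma~\ref{L:chart}(iii). This proves (i).

For (ii), work at a site clear for all four points. If $q\approx h\cdot p$, then (i) and Lemma~\ref{L:chart}(iii) give $S_vq\approx\big(\exp(v)\,h\exp(-v)\big)\cdot S_vp$.

For (iii), note that $p\approx\exp(-v)\cdot S_vp$ whenever $p$ and $S_vp$ are typical. Two such points with the same image are therefore within $O(r^\infty)$ of each other. Unless they are that close to the boundary of a cell, they lie over the same cell and so are equal. Hence $S_v$ is injective off a set of measure $O(r^9)$. This forces $\varkappa(\exp v)\le1+O(r^9)$. Taking $\pm v$ of norm $r$ in each $\hh_\chi$ and letting $r\to0$, we see that $\varkappa$ is trivial. The Jacobian is therefore $1+O(r^\infty)$, and (iii) follows.
\end{proof}

We take $S_0$ to be the identity. Fix a basis $e_1,\dots,e_D$ of $\hh$ adapted to the splitting. For $h=\exp(t_1e_1)\cdots\exp(t_De_D)$ of size $O(r)$, put
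\[
S_h=S_{t_1e_1}\circ\cdots\circ S_{t_De_D}.
\]
If $h\in H_a$, only basis vectors in $\pp_a$ occur. For maps $F,F'$, write $F\simeq F'$ if $Fp\approx F'p$ off a set of measure $O(r^9)$. By Lemma~\ref{L:step}, this relation survives composition on either side with a bounded number of maps $S_h$.

\begin{lem}[Relations]\label{L:rel}
For $h,h'\in H$ of size $O(r)$ and fixed $g\in\wt G$,
\[
S_hS_{h'}\simeq S_{hh'},\qquad g\,S_h\simeq S_{\ro(g)h}\,g.
\]
Moreover, the maps $S_h$ constructed at the scales $r$ and $r/2$ are related by $\simeq$.
\end{lem}

\begin{proof}
Suppose first that $h,h'\in H_a$. The two sides of the first relation involve at most $3D+1$ points, all typical off a set of measure $O(r^9)$. At a site $z$ given by $(*)$, Lemmas~\ref{L:step}(i) and~\ref{L:flows}(i) show that both sides send $p$ to within $O(r^\infty)$ of $(hh')\cdot_zp$.

In general, write $h=h^-h^+$ with $h^-\in H_a$ and $h^+\in N_a$, and put $S^a_h=S_{h^-}S_{h^+}$. We claim that $S^a_h$ is independent of $a$ up to $\simeq$. For $a$ near any given $a_0$, we have $\pp_a\se\pp_{a_0}$ and $\nn_a=(\nn_a\cap\pp_{a_0})\oplus\nn_{a_0}$. Write accordingly $h^+=h_1h_2$. The first case, applied in $H_{-a}$ and then in $H_{a_0}$, gives
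\[
S^a_h\simeq S_{h^-}S_{h_1}S_{h_2}\simeq S_{h^-h_1}S_{h_2}=S^{a_0}_h.
\]
The circle is connected and there are only finitely many pairs $(\pp_a,\nn_a)$, so the claim follows.

Denote the common value by $S'_h$. For any $a$ and any $k\in H_a$ of size $O(r)$, the first case gives $S_kS'_h\simeq S'_{kh}$. Every basis vector lies in some $\pp_a$. Applying this one letter at a time, we get $S_hS'_{h'}\simeq S'_{hh'}$. Taking $h'=1$ shows that $S_h\simeq S'_h$, and the first relation follows.

For the second relation, we may assume by symmetry that $g\in\wt\Lambda$. Let $a=(\pm1,0)$. Since $g$ commutes with $\wt\Gamma$ modulo $K$, the map $\ro(g)$ preserves $\pp_a$. By the first relation, it suffices to treat $h\in H_a$. Use $(*)$ to choose a site $z$ for the $2D+2$ points involved in $S_hp$ and $S_{\ro(g)h}\,gp$. As $z$ is within $2b$ of the first axis, $g_zgg_z^{-1}$ is, modulo $K$, a product of $g$ and at most $4b$ steps. So Lemma~\ref{L:flows}(ii) applies to it, and gives $g(h\cdot_zp)\approx(\ro(g)h)\cdot_zgp$.

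Finally, the argument for $(*)$ yields a site that is clear for $(p,\chi)$ at both scales. So the last statement follows from Lemma~\ref{L:step}(i).
\end{proof}

\subsection{Proof of Theorem~\ref{T:int}}
Consider words of length $O(1/r)$ in the maps $S_h$ with $|h|=O(r)$. By Lemma~\ref{L:step}(iii), such a word moves $m$ by $O(r^8)$ in total variation. Apply it to two random points $p\approx q$, each with law within $O(r^8)$ of $m$. With probability $1-O(r^7)$, all intermediate points are typical. Since $(1+O(r))^{O(1/r)}$ is bounded, Lemma~\ref{L:step}(ii) shows that the images again satisfy $\approx$. In particular:
\begin{itemize}
\item[$(**)$] Using one relation of Lemma~\ref{L:rel} inside such a word changes its value by $O(r^\infty)$, off a set of measure $O(r^7)$.
\end{itemize}

For a Lipschitz path $c:[0,1]\to H$ starting at $1$, put
\[
S_c^{(r)}=S_{h_{1/r}}\cdots S_{h_2}S_{h_1},\qquad h_j=c(jr)\,c((j-1)r)^{-1}.
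\]
A Lipschitz homotopy with fixed endpoints amounts to $O(r^{-2})$ uses of $(**)$. Passing from $r$ to $r/2$, one letter at a time from the right, amounts to $O(1/r)$ uses. Each operation therefore changes $S_c^{(r)}$ by $O(r^\infty)$ off a set of measure $O(r^5)$.

It follows that $S_c^{(r)}$ converges almost everywhere as $r\to0$. Since $H$ is simply connected, the limit $T_h$ depends only on $h=c(1)$. We have $T_hp\approx S^{(r)}_cp$ off a set of measure $O(r^5)$, and $T_h$ preserves $m$.

Let $c'$ be a path ending at $h'$. By the first paragraph,
\[
T_hT_{h'}p\approx S^{(r)}_cT_{h'}p\approx S^{(r)}_cS^{(r)}_{c'}p
\]
with probability tending to one. The last word follows a path to $hh'$. Using a homotopy once more and letting $r\to0$, we get $T_hT_{h'}=T_{hh'}$. In the same way, the second relation of Lemma~\ref{L:rel} gives $gT_h=T_{\ro(g)h}\,g$.

Finally, let $|h|\le r$. Use the path $t\mapsto\exp(t\log h)$ and contract its word to a single letter. This gives $T_hp\approx S_hp$ off a set of measure $O(r^5)$, uniformly in $h$. By Lemma~\ref{L:blocks}, off a further set of measure $O(e^{-b}+r^9)$, none of the $D+1$ points involved in $S_hp$ has a bad block. A common good site $z$ in the block of the origin is then clear for all of them and for every $\chi$. So $S_hp\approx h\cdot_zp$. If moreover $p\in\wh\Omega$, then Lemma~\ref{L:flows}(ii) gives $h\cdot_zp\approx\fhi_h(p)$. This proves~\eqref{e:taylor}. The same formula shows that $T_h$ tends to the identity in measure as $h\to1$, so $T$ is continuous.\hfill\qedsymbol

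\section{Additional Considerations}
Two questions remain. First, we do not know whether the isomorphism of Theorem~\ref{T:main} is always smooth on an open set of full measure, as it is in the Katok--Lewis examples and in the analytic setting of~\cite{RW}.

Second, Corollary~\ref{C:dich} does not classify the actions that have a non-trivial isometric factor without being measurably isometric. Weak mixing enters in Theorem~\ref{T:cocycle} and in Lemma~\ref{L:const}. Without it, the brackets of the fields $X_v$ could a priori vary over the isometric factor, and one would have to integrate a Lie algebroid rather than a Lie algebra.

\end{document}
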